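\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\SGr}{\mathsf{SGr}}
\newcommand{\OGr}{\mathsf{OGr}}
\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SP}{\mathsf{Sp}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\Sym}{\operatorname{\mathsf{Sym}}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\RHom}{\operatorname{\mathsf{RHom}}}
\newcommand{\Ext}{\operatorname{\mathsf{Ext}}}
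\newcommand{\RG}{\mathsf{R}\Gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\TV}{\widetilde{V}}
\newcommand{\TX}{\widetilde{X}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Exceptional bundles on isotropic Grassmannians]{Exceptional collections of vector bundles for odd symplectic and other isotropic Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a vector space of even or odd dimension, equipped with a skew-symmetric form of maximal rank or with a nondegenerate symmetric form. For every $k$ we find a full exceptional collection of vector bundles on the Grassmannian of $k$-dimensional isotropic subspaces of $V$. The main case is that of the odd symplectic Grassmannians, which are not homogeneous. As a consequence, every smooth Schubert variety of a classical group carries a full exceptional collection of vector bundles.
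\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $\kk$ of characteristic zero. The bounded derived category $\D^b(X)$ of coherent sheaves is seldom accessible to direct computation, but it reduces to linear algebra when it has generators of the following kind.

\begin{definition}[\cite{B}]
A sequence $(E_1,\dots,E_m)$ in $\D^b(X)$ is an {\sf exceptional collection} if $\RHom(E_i,E_j)$ equals $\kk$ for $i=j$ and vanishes for $i>j$. It is {\sf full} if it generates $\D^b(X)$ as a triangulated category.
\end{definition}

The collections of Beilinson \cite{Bei} on projective spaces and of Kapranov \cite{Ka1} on Grassmannians and quadrics consist of vector bundles. They led to the following well-known problem.

\begin{conjecture}\label{conj}
For a semisimple group $G$ and a parabolic subgroup $P$, the variety $G/P$ has a full exceptional collection of vector bundles.
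\end{conjecture}

Samokhin and van der Kallen \cite{SvdK} have produced full exceptional collections on all $G/P$. Their objects are defined as complexes, so what remains of the conjecture is local freeness. One can ask the same question for smooth Schubert varieties. For classical groups it reduces to ordinary Grassmannians and to the three series of isotropic Grassmannians below, where $N=\dim V$.

{\bf (Symplectic, $N$ even.)} Kuznetsov \cite{K} found a full exceptional collection of vector bundles on $\SGr(2,N)$. Kuznetsov and Polishchuk \cite{KP} constructed exceptional collections of the expected length on $\SGr(k,N)$ for all $k$. That these are full and consist of vector bundles was shown by Fonarev \cite{F1} for $k=N/2$ and by Guseva and Novikov \cite{GN} in general.

{\bf (Orthogonal.)} The variety $\OGr(2,N)$ was treated in \cite{K} for odd $N$ and by Kuznetsov and Smirnov \cite{KS} for even $N$. For $k\ge3$ there are the collections of \cite{KP}, and full collections on a few spinor varieties; see the list in \cite{GN}.

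{\bf (Odd symplectic, $N$ odd.)} Here the skew form has a one-dimensional kernel. The variety $\SGr(k,N)$ is a smooth Schubert variety in $\SGr(k,N+1)$, and it is not homogeneous for $2\le k<N/2$ \cite{Mi}. In this range, full exceptional collections of vector bundles were found for $k=2$ in \cite{K}, for $\SGr(3,7)$ by Fonarev \cite{F2}, and for $\SGr(3,9)$ by Cattani \cite{C}. The survey \cite{F3} conjectures that all odd symplectic flag varieties have full exceptional collections.

We obtain vector bundles on all odd symplectic Grassmannians. The other two series are covered by the same argument.

\begin{theorem}\label{main}
Let $V$ carry a skew-symmetric form of maximal rank or a nondegenerate symmetric form. For every $k$, each connected component of the Grassmannian of $k$-dimensional isotropic subspaces of $V$ has a full exceptional collection of vector bundles.
\end{theorem}

\begin{corollary}\label{schubert}
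Let $G$ be a semisimple group with simple factors of types $A$, $B$, $C$, $D$. Every smooth Schubert variety in every $G/P$ has a full exceptional collection of vector bundles. In particular, this holds for all odd symplectic flag varieties.
\end{corollary}

For a nondegenerate form the collection consists of tensor products $\CG^\lambda\otimes\CS_r^\kappa$. The bundle $\CS_r^\kappa$ is irreducible and generalizes the spinor bundle. The bundle $\CG^\lambda$ is a multiplicity space in a module over a universal Clifford algebra. Exceptionality comes from one estimate in the Borel--Bott--Weil theorem. For fullness, we turn an object orthogonal to the collection into a complex on a space of bilinear forms, and use induction to show that this complex is supported at the zero form. A comparison of weights then shows that it vanishes.

In the odd symplectic case the bundles $\CS_r^\kappa$ have too many endomorphisms. We replace them by quotient sheaves, which gives a full exceptional collection of sheaves that are not all locally free. We then show that mutations through line bundles replace these sheaves by their syzygies. The collection contains enough line bundles to make the syzygies locally free.

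Several ingredients come from earlier work. Our index sets are modelled on the blocks of \cite{KP}, although the twists and the exceptional objects are different. On a quadric, the $\CG^\lambda$ are the bundles $\Psi_i$ of \cite{Ka1}. Transporting a dual collection from a smaller isotropic Grassmannian is an idea used in \cite{F1}. Clifford algebras of intersections of quadrics go back to \cite{BEH,Ka2}; for recent work on orthogonal Grassmannian fibrations see \cite{Sh}. The fullness argument is in the spirit of support varieties \cite{AB}.

We do not prove Conjecture~\ref{conj} for exceptional groups. We also make no claim about positive characteristic, about strongness, or about a Lefschetz shape like that of the collections in \cite{K}.

Sections~\ref{s_mut} and~\ref{s_bbw} contain preliminaries, and section~\ref{s_cl} introduces the bundles. Nondegenerate forms are treated in section~\ref{s_nondeg}, odd symplectic forms in section~\ref{s_odd}, and Schubert varieties in section~\ref{s_sch}.

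\section{Mutations of exceptional collections}\label{s_mut}

All functors between derived categories are derived. The following facts are in \cite{B,BK}. An exceptional collection $(E_1,\dots,E_m)$ is full if and only if every $F$ with $\RHom(E_i,F)=0$ for all $i$ is zero. The {\sf left mutation} $\LL_EF$ is the cone of the evaluation map $\RHom(E,F)\otimes E\to F$. For exceptional $E$ it is an exact functor of $F$. Each of the two operations below takes a full exceptional collection to another one:
\begin{itemize}
\item replacing two neighbours $(E,F)$ by $(\LL_EF,E)$;
\item replacing $(E_1,\dots,E_m)$ by $(E_m\otimes\omega_X,E_1,\dots,E_{m-1})$.
\end{itemize}

\begin{lemma}\label{fibration}
Let $f:Y\to B$ be a Zariski locally trivial fibration of smooth connected projective varieties with fiber $X$. If $B$ and $X$ have full exceptional collections of vector bundles, then so does $Y$.
\end{lemma}
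\begin{proof}
Any two nonempty open subsets of $B$ have a nonempty connected intersection. So, after composing the local trivializations with constant automorphisms, we may assume that the transition functions take values in the identity component of $\mathrm{Aut}(X)$. An exceptional bundle $E$ on $X$ is rigid, hence its isomorphism class is fixed by this component. Since $E$ is also simple, the bundles on the open sets $f^{-1}(B')$ that are fiberwise isomorphic to $E$ form an $\CO_B^*$-gerbe in the Zariski topology. As $B$ is smooth, $H^2_{\mathrm{Zar}}(B,\CO_B^*)=0$, so $E$ extends to a bundle on $Y$.

We obtain bundles $E_1,\dots,E_m$ on $Y$ restricting to a full exceptional collection on every fiber. By \cite[Theorem~3.1]{S}, the functors $f^*(-)\otimes E_i$ are fully faithful and their images form a semiorthogonal decomposition of $\D^b(Y)$.
\end{proof}

\section{The Borel--Bott--Weil theorem}\label{s_bbw}

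Let $\CV^\alpha$ be the irreducible homogeneous bundle of highest weight $\alpha$ on $G/P$, with the convention that dominant weights give globally generated bundles. Let $\rho$ be the half-sum of the positive roots.

\begin{theorem}[see \cite{D}]\label{bbw}
Let $q:G/P\to G/P'$ be the projection, where $P\subset P'\subset G$, and let $W'$ be the Weyl group of the Levi subgroup of $P'$. If $\alpha+\rho$ is singular, that is, fixed by a reflection in $W'$, then $q_*\CV^\alpha=0$. Otherwise $q_*\CV^\alpha=\CV^{w(\alpha+\rho)-\rho}[-\ell(w)]$, where $w\in W'$ makes $\alpha+\rho$ dominant for this Levi subgroup.
\end{theorem}

On $\Gr(a,V)$ we write $\CU$ for the tautological subbundle, $\CQ=V/\CU$, and $\CO(1)=\det\CU^*=\det\CQ$. Schur functors are denoted by $\Sigma^\lambda$. The bundle $\Sigma^\eta\CU^*\otimes\Sigma^\gamma\CQ^*$ has highest weight $(\eta,\gamma)$. Up to a harmless constant,
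\[
\rho=(a,\dots,1;\,0,-1,\dots,a+1-N).
\]

\begin{lemma}\label{bottgr}
Let $\dim E=a$, and let $M$ be a sum of representations $\Sigma^\theta E$ with $\theta\in\ZZ^a$ nonincreasing and $\theta_1\le N-a$. The corresponding bundle $M(\CU)$ on $\Gr(a,V)$ has no higher cohomology, and
\[
H^0(M(\CU))=(M\otimes\Sym(V^*\otimes E))^{\GL(E)}.
\]
\end{lemma}
\begin{proof}
The summands are $\Sigma^\eta\CU^*$ with $\eta_a\ge a-N$. If $\eta_a\ge0$, the only cohomology is $H^0=\Sigma^\eta V^*$. Otherwise $(\eta,0)+\rho$ has a repeated entry. Now apply the Cauchy formula.
\end{proof}

For a root system of rank $l$ and type $C$, $B$ or $D$, put $e=1$, $1/2$ or $0$ respectively. In the standard coordinates $\rho=(l-1+e,\dots,1+e,e)$.

\begin{lemma}\label{cube}
Let $\alpha$ be a weight of such a root system, with $l\ge2$ in type $D$, and put $R=l-1+e$. If all entries of $\alpha+\rho$ have absolute value at most $R$, then $\alpha+\rho$ is singular or conjugate to $\rho$. If they all have absolute value less than $R$, then $\alpha+\rho$ is singular.
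\end{lemma}
\begin{proof}
The Weyl group acts by signed permutations. If $\tau$ is dominant, then $\tau_1\ge|\tau_i|$ for all $i$. So the first entry of $\tau+\rho$ is at least $R$, with equality only for $\tau=0$.
\end{proof}

\section{Clifford bundles}\label{s_cl}

Let $b$ be the form on $V$. If $b$ is skew, put $\eps=1$ and $I(A)=\Lambda^2A$. If $b$ is symmetric, put $\eps=-1$ and $I(A)=S^2A$. For $\dim A=a$ we have
\begin{equation}\label{det}
\det I(A)=(\det A)^{a-\eps}.
\end{equation}
In particular, all weights of $\Lambda^\bullet I(A)$ have entries at most $a-\eps$.

From now on $k\ge1$, with $2k\le N$ in the skew case and $2k<N$ in the symmetric case. Nothing is lost, because $\SGr(k,2k-1)\cong\SGr(k-1,2k-2)$ and each component of $\OGr(k,2k)$ is isomorphic to $\OGr(k-1,2k-1)$. For $0\le a\le k$ let $X_a\subset\Gr(a,V)$ be the isotropic Grassmannian. It is smooth and connected, and it is the zero locus of a regular section of $I(\CU^*)$; see \cite{Mi} for the odd symplectic case. Put
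\[
X=X_k,\qquad w_r=N-2k+\eps+r.
\]
By adjunction, $\omega_X=\CO(-k-w_0)$.

For a vector space $A$, let $\Cl_A$ be the Clifford algebra over $\Sym I(A)$ generated by $V\otimes A$ with the relations
\[
(x\otimes\alpha)(y\otimes\beta)+(y\otimes\beta)(x\otimes\alpha)=b(x,y)\,\alpha\beta .
\]
Here $\alpha\beta\in I(A)$ is the exterior or symmetric product. On any of the isotropic Grassmannians, $\CU\otimes A$ generates an exterior subalgebra of $\Cl_A\otimes\CO$. By the Poincar\'e--Birkhoff--Witt theorem, $\Cl_A\otimes\CO$ is locally free as a right module over this subalgebra. The quotient by the left ideal generated by $\CU\otimes A$,
\[
\GG_A=(\Cl_A\otimes\CO)\big/\Cl_A\cdot(\CU\otimes A),
\]
has a finite filtration with factors $\Lambda^i(\CQ\otimes A)\otimes\Sym I(A)$. It is a sum of polynomial functors of $A$.

\begin{definition}
The {\sf Clifford bundles} $\CG^\lambda$, indexed by partitions $\lambda$, are defined by $\GG_A=\bigoplus_\lambda(\CG^\lambda)^*\otimes\Sigma^\lambda A$.
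\end{definition}

By the Cauchy formula and the Littlewood--Richardson rule,
\begin{equation}\label{filt}
\text{$\CG^\lambda$ is filtered by bundles $\Sigma^{\mu^T}\CQ^*$, $\mu\subset\lambda$, with $\mu=\lambda$ occurring once.}
\end{equation}
The standard resolution of the trivial $\Lambda^\bullet(\CU\otimes A)$-module gives a left resolution $\Cl_A\otimes S^\bullet(\CU\otimes A)$ of $\GG_A$. Put $E=A^*$, and let $\Cl_A^\vee$ be the graded dual of $\Cl_A$. Dualizing, we get a right resolution
\begin{equation}\label{bigres}
\bigoplus_\lambda\CG^\lambda\otimes\Sigma^\lambda E\ \simeq\ \Cl_A^\vee\otimes S^\bullet(\CU^*\otimes E).
\end{equation}
Its differential is the action of the canonical element of $(V\otimes A)\otimes(V^*\otimes E)$. The component of $\Sigma^\lambda E$ is an exact sequence
\begin{equation}\label{res}
0\to\CG^\lambda\to C^0\to C^1\to\dots\to C^{|\lambda|}=\Sigma^\lambda\CU^*\to0,
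\end{equation}
where $C^i$ is a sum of bundles $\Sigma^\mu\CU^*$ with $\mu\subset\lambda$ and $|\mu|=i$.

\begin{lemma}\label{dual}
Let $a\le k$. Let $\lambda,\mu,\nu$ be partitions with at most $a$ rows, and suppose $\nu_1\le N-2a+\eps$. Then on $X_a$:
\begin{enumerate}
\item $\RHom(\Sigma^\nu\CU^*,\Sigma^\mu\CU^*)$ is zero unless $\nu\subset\mu$, and equals $\kk$ if $\nu=\mu$;
\item $\RHom(\Sigma^\nu\CU^*,\CG^\lambda)$ is zero unless $\nu=\lambda$, and equals $\kk[-|\lambda|]$ if $\nu=\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\dim A=a$. Let $Z\subset\Hom(E,V)=V\otimes A$ be the scheme of maps with isotropic image (the Littlewood variety of \cite{SSW}). It is defined by the space of quadrics $I(E)$. Maps of rank $c\le a$ form a stratum of dimension
\[
ca+\dim X_c=ca+c(N-c)-c(c-\eps)/2 .
\]
From $c-1$ to $c$ this number grows by at least $N-2a+1>0$. The stratum $c=a$ is a $\GL(E)$-bundle over $X_a$, so it is smooth of the expected dimension. Thus $Z$ is a reduced complete intersection in which this stratum is dense. Put $\mathsf R=\kk[Z]$. A complete intersection of quadrics is a Koszul algebra, and its dual is the corresponding Clifford algebra \cite{BEH,Ka2}. In other words, $\Cl_A^\vee\otimes\mathsf R$ is a resolution of $\kk$.

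The total space of $\mathcal{H}om(E,\CU)$ over $X_a$ maps to $Z$. The tautological map $E\to\CU$ on it gives a homomorphism of equivariant $\mathsf R$-modules
\begin{equation}\label{free}
\Sigma^\nu E\otimes\mathsf R\to H^0\big(X_a,\Sigma^\nu\CU\otimes\Sym(\CU^*\otimes E)\big).
\end{equation}
It is an isomorphism over the dense stratum, so it is injective. The multiplicity space of $\Sigma^\mu E$ in its target is $H^0(X_a,\Sigma^\nu\CU\otimes\Sigma^\mu\CU^*)$.

To compute this space, use the Koszul resolution $\Lambda^\bullet I(\CU)$ of $\CO_{X_a}$ on $\Gr(a,V)$. Since $\nu_1+a-\eps\le N-a$, lemma~\ref{bottgr} applies to every term $\Lambda^iI(\CU)\otimes\Sigma^\nu\CU\otimes\Sigma^\mu\CU^*$. Hence $\Sigma^\nu\CU\otimes\Sigma^\mu\CU^*$ has no higher cohomology on $X_a$, and its space of sections has dimension
\[
\sum_i(-1)^i\dim\Hom_{\GL(E)}\big(\Sigma^\mu E,\ \Sigma^\nu E\otimes\Lambda^iI(E)\otimes\Sym(V^*\otimes E)\big).
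\]
As $Z$ is a complete intersection, this is the multiplicity of $\Sigma^\mu E$ in $\Sigma^\nu E\otimes\mathsf R$. So \eqref{free} is an isomorphism, and (1) follows.

Now tensor \eqref{bigres} with $\Sigma^\nu\CU$ and apply $\RG$. The result is $\Sigma^\nu E\otimes(\Cl_A^\vee\otimes\mathsf R)[-|\nu|]\simeq\Sigma^\nu E[-|\nu|]$, which proves (2).
\end{proof}

We turn to the second family of bundles. If $b$ is nondegenerate, put $\TV=V$. In the odd symplectic case, embed $V$ as a hyperplane in a symplectic space $\TV$. Let $\TX_a$ be the isotropic Grassmannians of $\TV$, and put $\TX=\TX_k$. They are homogeneous under $G=\SP(\TV)$ or $G=\Spin(\TV)$. Write the rank of $G$ as $k+s$, and write weights as $(\eta;\kappa)$ with $k$ and $s$ entries. Thus $\Sigma^\eta\CU^*=\CV^{(\eta;0)}$ on $\TX$.

Call an integer $r$ {\sf admissible} if $0\le r\le k$ and, in the skew case, $r$ is even. For admissible $r$, let $K_r$ be the set of dominant weights $\kappa=(\kappa_1,\dots,\kappa_s)$ of the symplectic or orthogonal factor of the Levi subgroup such that
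\[
\kappa_i\in r/2+\ZZ,\qquad|\kappa_i|\le r/2 .
\]
If $s=0$, then $K_r$ has one element. For $\kappa\in K_r$ put
\[
\CS_r^\kappa=\CV^{(-r/2,\dots,-r/2;\,\kappa)}\big|_X .
\]
For $r=0$ this is $\CO_X$, and for $r=1$ these are spinor bundles. All weights of the representation with highest weight $\kappa$ satisfy the two conditions above. Therefore
\begin{equation}\label{tensor}
\text{$\CS_r^\kappa\otimes\CS_t^{\kappa'}$ is a direct sum of bundles $\CS_{r+t}^{\kappa''}$, if $r+t\le k$.}
\end{equation}

The two families are related as follows. A point $\pi$ of $\operatorname{Spec}\Sym I(A)$ is a bilinear form on $A$ with the same symmetry as $b$. Let $\GG_\pi$ be the fiber of $\GG_A$ at $\pi$. It is a vector bundle on $X$ filtered by the $\Lambda^i(\CQ\otimes A)$.

\begin{lemma}\label{fiber}
Let $\pi$ be nondegenerate and $\dim A=t\le k$. Then a direct sum of copies of $\GG_\pi^*$ is isomorphic to a direct sum of bundles $\CS_t^\kappa$, $\kappa\in K_t$. If $b$ is skew and $t=2$, every $\kappa\in K_2$ occurs.
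\end{lemma}
\begin{proof}
The algebra $\Cl(\TV\otimes A)$ of the form $b\otimes\pi$ is a free right module over $\Cl(V\otimes A)$. So the bundle $\GG_\pi$ of $\TX$ restricts to a sum of copies of the bundle $\GG_\pi$ of $X$, and we may assume $V=\TV$.

The group $G$ is simply connected, hence it maps to $\Spin(V\otimes A)\subset\Cl:=\Cl(V\otimes A)$. Right multiplication by $g^{-1}$ makes $\GG_\pi$ a $G$-equivariant bundle. Fix a point $U\in X$ and put $L=U\otimes A$ and $S_0=U^\perp/U$. The standard anti-involution identifies the fiber of $\GG_\pi$ at $U$ with $\Cl/L\cdot\Cl$, on which the stabilizer acts by left multiplication.

As a module over $\Lambda^\bullet L$ and the Levi subgroup, $\Cl$ is a multiple of $\Lambda^\bullet L\otimes(\det L)^{-1/2}\otimes\Cl(S_0\otimes A)$. So the fiber is a multiple of $(\det U^*)^{t/2}\otimes\Cl(S_0\otimes A)$. The center of $\GL(U)$ acts on it with a single weight, hence the unipotent radical acts trivially. The module $\Cl(S_0\otimes A)$ is a sum of spin representations, so each entry of each of its weights is a sum of $t$ terms $\pm1/2$. This proves the first claim. If $b$ is skew and $t=2$, the spin representation is $\Lambda^\bullet S_0$. It contains all highest weights $(1^c,0^{s-c})$, $0\le c\le s$, and these form $K_2$.
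\end{proof}

\section{Symplectic and orthogonal Grassmannians}\label{s_nondeg}

Consider the set
\[
\Upsilon=\{(r,\lambda,\kappa)\mid r\text{ admissible},\ \ w_r\ge\lambda_1\ge\dots\ge\lambda_{k-r}\ge0,\ \ \kappa\in K_r\}.
\]
Order it by decreasing $r$, then by decreasing $|\lambda|$, then by decreasing $|\kappa|=\sum\kappa_i$, breaking ties arbitrarily.

\begin{theorem}\label{nondeg}
If $b$ is nondegenerate, the vector bundles $\CG^\lambda\otimes\CS_r^\kappa$, $(r,\lambda,\kappa)\in\Upsilon$, form a full exceptional collection on $X$.
\end{theorem}

The lemma and the two propositions below will be used again in section~\ref{s_odd}, so \emph{they include the odd symplectic case}.

We begin with semiorthogonality. Let $\CK_r\subset\D^b(X)$ be the triangulated subcategory generated by the $\CS_r^\kappa$, $\kappa\in K_r$. Fix an admissible $r$ and put $a=k-r$. Let $\Fl$ be the variety of isotropic flags $\CU_a\subset\CU$ of dimensions $a$ and $k$ in $V$, with projections $p:\Fl\to X$ and $q:\Fl\to X_a$.

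\begin{lemma}\label{push}
Let $r'\le r$ be admissible, $K\in\CK_r$, $K'\in\CK_{r'}$, and let $\beta$ be a partition with $\beta_1\le w_{r'}$. The object
\[
q_*\big(\Sigma^\beta(\CU/\CU_a)\otimes p^*(K'^*\otimes K)\big)
\]
is zero if $r'<r$, and is a sum of shifts of $\CO_{X_a}$ if $r'=r$.
\end{lemma}
\begin{proof}
The case $r=0$ is trivial, so let $r>0$. By lemma~\ref{dual} the sheaf $\CO_{X_a}$ is exceptional, so sums of its shifts form a triangulated subcategory. We may therefore take $K=\CS_r^\kappa$ and $K'=\CS_{r'}^{\kappa'}$. Put $d=(r-r')/2$.

Suppose first that $b$ is nondegenerate. Then $w_{r'}=2s+2e-1+r'$ in each of the types $B$, $C$, $D$. The bundle we push forward is a sum of irreducible bundles with highest weights
\[
(\underbrace{-d,\dots,-d}_{a};\ -d-\beta_r,\dots,-d-\beta_1;\ \sigma),\qquad|\sigma_i|\le r-d .
\]
The fibers of $q$ correspond to the root system on the last $r+s$ coordinates. Put $R=r+s-1+e$ and add $\rho$. The middle $r$ entries become at most $R-d$ and at least
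\[
s+e-d-w_{r'}=-(R-d).
\]
The last $s$ entries have absolute value at most $s-1+e+r-d=R-d$. By lemma~\ref{cube} and theorem~\ref{bbw}, the direct image of each summand is zero if $d>0$. If $d=0$, it is zero or a shift of $\CV^0=\CO_{X_a}$.

In the odd symplectic case, take the analogous flag variety of $\TV$, which is smooth over $\TX_a$, and restrict it to $X_a$. Inside this restriction, $\Fl$ is the zero locus of a regular section of $(\CU/\CU_a)^*$. The Koszul resolution replaces $\Sigma^\beta(\CU/\CU_a)$ by the bundles $\Sigma^\beta(\CU/\CU_a)\otimes\Lambda^i(\CU/\CU_a)$. Their summands have first row at most $w_{r'}+1$, which is the value of $w_{r'}$ for $\TV$. So the claim follows from the nondegenerate case by base change.
\end{proof}

\begin{proposition}\label{hom}
Let $(r,\lambda)$ and $(r',\lambda')$ occur in $\Upsilon$, and let $K\in\CK_r$, $K'\in\CK_{r'}$. Suppose that $r'<r$, or that $r'=r$ and $|\lambda'|\le|\lambda|$. Then
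\[
\RHom(\CG^{\lambda'}\otimes K',\CG^\lambda\otimes K)=
\begin{cases}
\RHom(K',K),&\text{if $(r',\lambda')=(r,\lambda)$,}\\
0,&\text{otherwise.}
\end{cases}
\]
\end{proposition}
\begin{proof}
The map $p$ is the Grassmann bundle $\Gr(a,\CU)$, so $p_*\Sigma^\mu\CU_a^*=\Sigma^\mu\CU^*$ for partitions $\mu$ with at most $a$ rows. The complexes \eqref{res} are compatible with the restriction $\CU^*\to\CU_a^*$. Hence $\CG^\lambda=p_*q^*\CG_a^\lambda$, where $\CG_a^\lambda$ is the Clifford bundle on $X_a$. For $\mu\subset\lambda'$ the projection formula gives
\begin{equation}\label{adj}
\RHom(\Sigma^\mu\CU^*\otimes K',\CG^\lambda\otimes K)
=\RG\big(X_a,\CG_a^\lambda\otimes q_*p^*(\Sigma^\mu\CU\otimes K'^*\otimes K)\big).
\end{equation}
The bundle $p^*\Sigma^\mu\CU$ is filtered by bundles $\Sigma^\nu\CU_a\otimes\Sigma^\beta(\CU/\CU_a)$ with $\nu,\beta\subset\mu$ and $|\nu|+|\beta|=|\mu|$. In particular $\beta_1\le w_{r'}$. If $r'<r$, lemma~\ref{push} shows that \eqref{adj} vanishes.

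Let $r'=r$. Write the direct image in lemma~\ref{push} as $C_\beta\otimes\CO_{X_a}$, with $C_\beta$ a graded vector space. Taking $\RG$ shows that $C_\varnothing=\RHom(K',K)$. The factor $(\nu,\beta)$ contributes $\RHom(\Sigma^\nu\CU_a^*,\CG_a^\lambda)\otimes C_\beta$ to \eqref{adj}. Since $\nu_1\le w_r\le N-2a+\eps$, this is zero unless $\nu=\lambda$, by lemma~\ref{dual}. As $\nu\subset\mu\subset\lambda'$ and $|\lambda'|\le|\lambda|$, the equality $\nu=\lambda$ forces $\mu=\lambda'=\lambda$ and $\beta=\varnothing$. In that case the factor occurs once, and \eqref{adj} equals $\RHom(K',K)[-|\lambda|]$.

In both cases the resolution \eqref{res} of $\CG^{\lambda'}$ finishes the proof.
\end{proof}

Next comes fullness.

\begin{proposition}\label{gen}
Let $F\in\D^b(X)$. If $\RHom(\CG^\lambda\otimes\CS_r^\kappa,F)=0$ for all $(r,\lambda,\kappa)\in\Upsilon$, then $F=0$.
\end{proposition}
\begin{proof}
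By descending induction on the admissible integer $r$, we remove the bound on $\lambda_1$:
\begin{equation}\label{ind}
\RHom(\CG^\lambda\otimes\CS_r^\kappa,F)=0\quad\text{for $\kappa\in K_r$ and all $\lambda$ with at most $k-r$ rows.}
\end{equation}
Fix $r$ and $\kappa$, take $\dim A=a=k-r$, and put
\[
M=\RG\big(X,F\otimes(\CS_r^\kappa)^*\otimes\GG_A\big).
\]
The finite filtration of $\GG_A$ shows that $M$ is a perfect complex of $\GL(A)$-equivariant $\Sym I(A)$-modules. Its cohomology is
\begin{equation}\label{coh}
H^\bullet(M)=\bigoplus_\lambda\Ext^\bullet(\CG^\lambda\otimes\CS_r^\kappa,F)\otimes\Sigma^\lambda A,
\end{equation}
so we have to prove that $M=0$. The derived fiber of $M$ at a form $\pi$ is $\RHom(\GG_\pi^*\otimes\CS_r^\kappa,F)$.

Let $\pi$ have rank $t>0$. Then $r+t$ is admissible; in particular, for the largest $r$ there is no such $\pi$. Write $A=A_0\oplus A_1$, where $A_0$ is the kernel of $\pi$, and let $\pi_1=\pi|_{A_1}$. The Clifford algebra of $b\otimes\pi$ is the graded tensor product of $\Lambda^\bullet(V\otimes A_0)$ and $\Cl(V\otimes A_1)$. Therefore
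\[
\GG_\pi^*\cong\Lambda^\bullet(\CQ\otimes A_0)^*\otimes\GG_{\pi_1}^* .
\]
The first factor is a sum of bundles $\Sigma^{\mu^T}\CQ^*$, where $\mu$ has at most $k-r-t$ rows. By \eqref{filt} and induction on $|\mu|$, it lies in the category generated by the $\CG^\mu$ with such $\mu$. By lemma~\ref{fiber} and \eqref{tensor}, $\GG_{\pi_1}^*\otimes\CS_r^\kappa$ is a direct summand of a sum of bundles $\CS_{r+t}^{\kappa''}$. So \eqref{ind} for $r+t$ implies that the fiber of $M$ at $\pi$ vanishes. Thus $M$ is supported at the origin, and its cohomology is finite-dimensional.

Suppose $M\ne0$. Let $H^i(M)$ be its lowest nonzero cohomology module, and choose an irreducible representation $\Sigma^\lambda A$ in the socle of this module. By \eqref{coh} and the hypothesis on $F$, we have $\lambda_1>w_r$. The Koszul resolution of the origin shows that the derived fiber of $M$ at $0$ contains $\Sigma^\lambda A\otimes\det I(A)$ in degree $i-\dim I(A)$. By \eqref{det}, the first entry of the highest weight of this representation is
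\[
\lambda_1+a-\eps>w_r+a-\eps=N-k .
\]
On the other hand, this fiber is $\RG(X,F\otimes(\CS_r^\kappa)^*\otimes\Lambda^\bullet(\CQ\otimes A))$. Its weights have entries at most $\operatorname{rk}\CQ=N-k$. This contradiction proves \eqref{ind}.

For $r=0$, combining \eqref{ind} with \eqref{res} gives $\RHom(\Sigma^\lambda\CU^*,F)=0$ for all partitions $\lambda$. In particular $\RHom(\CO(j),F)=0$ for all $j\ge0$. By Serre duality $\RG(X,F^*\otimes\omega_X(j))=0$ for all $j\ge0$, and ampleness of $\CO(1)$ gives $F=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{nondeg}]
In view of the two propositions, it suffices to show that the $\CS_r^\kappa$ with fixed $r$ are exceptional and mutually orthogonal. The bundle $(\CS_r^{\kappa'})^*\otimes\CS_r^\kappa$ is a sum of bundles $\CV^{(0;\sigma)}$ with $|\sigma_i|\le r\le k$. By lemma~\ref{cube}, the weight $(0;\sigma)+\rho$ is singular or conjugate to $\rho$. In the latter case it has the same length as $\rho$, which forces $\sigma=0$ since $\sigma$ is dominant. Finally, by Schur's lemma, $\sigma=0$ occurs once if $\kappa=\kappa'$ and does not occur otherwise.
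\end{proof}

\section{Odd symplectic Grassmannians}\label{s_odd}

In this section $b$ is skew and $N$ is odd. Let $v$ span the kernel of $b$, so that $V=v^\perp\subset\TV$. We have
\[
w_0=N+1-2k=2s\ge2,\qquad\omega_X=\CO(-k-2s).
\]

\begin{theorem}\label{odd}
The variety $X=\SGr(k,N)$ has a full exceptional collection of vector bundles.
\end{theorem}

We first construct a full exceptional collection of sheaves.

Let $\CS=\CU^\perp/\CU$, with the orthogonal taken in $\TV$. This is a symplectic bundle of rank $2s$. Put $S_0=\kk^{2s}$ and $H=\SP(S_0)$. Let $V_\kappa$ be the irreducible $H$-module of highest weight $\kappa$, and let $\CS^{\langle\kappa\rangle}$ be the associated bundle. Then $\CS_r^\kappa=\CS^{\langle\kappa\rangle}(-r/2)$.

On $X$ the vector $v$ lies in $\CU^\perp$ and gives a section $\bar v$ of $\CS$. Its zero locus is $\{U\ni v\}\cong\SGr(k-1,N-1)$, which has codimension $2s$. The section $\bar v$ is the same thing as an $H$-equivariant map from the symplectic frame bundle of $\CS$ to $S_0$. Since $H$ is transitive on nonzero vectors, all fibers of this map have codimension $2s$. Both varieties are smooth, so the map is flat. Pullback and descent thus define an \emph{exact} functor $T\mapsto T_X$ from finitely generated $H$-equivariant $\kk[S_0]$-modules to coherent sheaves on $X$. It takes $V_\kappa\otimes\kk[S_0]$ to $\CS^{\langle\kappa\rangle}$.

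\begin{lemma}\label{invariants}
If $\sigma_1\le k$, the natural map $(V_\sigma\otimes\kk[S_0])^H\to\RG(X,\CS^{\langle\sigma\rangle})$ is an isomorphism.
\end{lemma}
\begin{proof}
The variety $X$ is the zero locus of a regular section of $\CU^*$ on $\TX$. So we consider the bundles $\Lambda^i\CU\otimes\CS^{\langle\sigma\rangle}$ on $\TX$, of highest weight $(0^{k-i},(-1)^i;\sigma)$. After adding $\rho$, the first $k$ entries form the set $\{s,\dots,s+k\}\setminus\{s+i\}$, and the last $s$ entries lie between $1$ and $s+k$. The weight is therefore singular unless the last entries are $(s+i,s-1,\dots,1)$, that is, unless $\sigma=(i)$. In this case the cohomology is $\kk[-i]$.

By the Koszul resolution, $\RG(X,\CS^{\langle\sigma\rangle})$ is $\kk$ if $\sigma$ has at most one row, and zero otherwise. The same is true of $(V_\sigma\otimes\kk[S_0])^H$. For $\sigma=(i)$ the map takes a generator to the nonzero section $\bar v^i$.
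\end{proof}

Let $\CW$ be the tautological bundle on the Lagrangian Grassmannian of $S_0$. For a partition $\kappa$ with at most $s$ rows, consider the $\kk[S_0]$-module
\[
T^\kappa=H^0\big(\SGr(s,S_0),\Sigma^\kappa\CW^*\otimes\Sym\CW^*\big).
\]
This is an instance of the Kempf--Lascoux--Weyman construction \cite{W}. For $\kappa\in K_r$ put $\CT_r^\kappa=(T^\kappa)_X(-r/2)$.

\begin{lemma}\label{standard}
There is an exact sequence
\begin{equation}\label{tres}
0\to P_s\to\dots\to P_1\to P_0=\CS_r^\kappa\to\CT_r^\kappa\to0,
\end{equation}
where $P_i$ is a sum of bundles $\CS_r^{\tau}$ with $\tau\subset\kappa$ and $|\tau|=|\kappa|-i$. If $\kappa'\in K_r$ and $|\kappa'|\le|\kappa|$, then $\RHom(\CT_r^{\kappa'},\CT_r^\kappa)$ equals $\kk$ for $\kappa'=\kappa$ and vanishes otherwise.
\end{lemma}
\begin{proof}
Since $(S_0/\CW)^*\cong\CW$, the algebra $\Sym\CW^*$ has the Koszul resolution $\Lambda^\bullet\CW\otimes\kk[S_0]$, of length $s$. The summands of $\Sigma^\kappa\CW^*\otimes\Lambda^i\CW$ are the $\Sigma^\tau\CW^*$, where $\tau$ is obtained from $\kappa$ by lowering $i$ distinct entries by one. If $\tau_s=-1$, then $\tau+\rho$ has a zero entry and the summand is acyclic. Otherwise its only cohomology is $H^0=V_\tau$. Taking sections we get a free resolution of $T^\kappa$, and our exact functor turns it into \eqref{tres}.

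For $\kappa',\tau\in K_r$, the summands $V_\sigma$ of $V_{\kappa'}^*\otimes V_\tau$ have $\sigma_1\le r\le k$. Applying lemma~\ref{invariants} to the terms of the resolution gives
\[
\RHom(\CS_r^{\kappa'},\CT_r^\kappa)=\Hom_H(V_{\kappa'},T^\kappa).
\]
By Pieri's rule and theorem~\ref{bbw}, $T^\kappa$ contains $V_\kappa$ once, and all its other summands $V_\sigma$ have $|\sigma|>|\kappa|$. The second claim now follows from the sequence \eqref{tres} for $\kappa'$.
\end{proof}

\begin{proposition}\label{sheaves}
The sheaves $\CG^\lambda\otimes\CT_r^\kappa$, $(r,\lambda,\kappa)\in\Upsilon$, form a full exceptional collection on $X$. Each of them has a locally free resolution of length at most $s$.
\end{proposition}
\begin{proof}
By \eqref{tres} and induction on $|\kappa|$, the sheaves $\CT_r^\kappa$ generate $\CK_r$. So exceptionality follows from proposition~\ref{hom} and lemma~\ref{standard}. The collection generates all the bundles $\CG^\lambda\otimes\CS_r^\kappa$, $(r,\lambda,\kappa)\in\Upsilon$, hence it is full by proposition~\ref{gen}. The resolution is \eqref{tres} tensored with $\CG^\lambda$.
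\end{proof}

To pass to vector bundles we need to control mutations through line bundles. Let $\CP\subset\D^b(X)$ be the smallest strictly full subcategory that contains all the bundles
\[
(\CU^*)^{\otimes i}\otimes\CQ^{\otimes j},\qquad i,j\ge0,
\]
and is closed under extensions, direct summands and the shift $[1]$. It is closed under tensor products and contains $\CO(1)$. Its objects have no cohomology sheaves in positive degrees. A sheaf with a finite left resolution by sheaves from $\CP$ belongs to $\CP$.

\begin{lemma}\label{vanishing}
If $F\in\CP$, then $H^{>0}(X,F(-1))=0$.
\end{lemma}
\begin{proof}
It is enough to treat $F=\Sigma^\alpha\CU^*\otimes\Sigma^\nu\CQ$, where $\alpha$ and $\nu$ are partitions. By the Koszul resolution of $\CO_X$, it suffices to show that $\Lambda^i(\Lambda^2\CU)\otimes F(-1)$ has no cohomology on $\Gr(k,V)$ in degrees above $i$.

The summands of $\Lambda^i(\Lambda^2\CU)$ are the $\Sigma^\beta\CU$, where $\beta=(c_1-1,\dots,c_h-1\mid c_1,\dots,c_h)$ in Frobenius notation and $\sum c_l=i$ \cite[\S2.3]{W}. For such $\beta$,
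\begin{equation}\label{frob}
\sum_l\max(0,\beta_l+1-l)=i .
\end{equation}
A summand $\Sigma^\eta\CU^*$ of $\Sigma^\beta\CU\otimes\Sigma^\alpha\CU^*(-1)$ satisfies $\eta_{k+1-l}\ge-\beta_l-1$, by the Littlewood--Richardson rule. Add $\rho$ to the highest weight of $\Sigma^\eta\CU^*\otimes\Sigma^\nu\CQ$. The entry in position $k+1-l$ is at least $l-\beta_l-1$. The last $N-k$ entries are distinct nonpositive integers, so at most $\max(0,\beta_l+1-l)$ of them exceed this entry. By \eqref{frob} there are at most $i$ inversions, and theorem~\ref{bbw} gives the claim.
\end{proof}

\begin{lemma}\label{syzygy}
Let $F$ be a sheaf with $F(-c)\in\CP$. Then $\LL_{\CO(c)}F=F_1[1]$ for a sheaf $F_1$ with $F_1(1-c)\in\CP$, and there is an exact sequence
\[
0\to F_1\to\Hom(\CO(c),F)\otimes\CO(c)\to F\to0 .
\]
\end{lemma}
\begin{proof}
After twisting, $c=0$. We first check that
\begin{equation}\label{stable}
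(\LL_\CO F)(1)[-1]\in\CP\qquad\text{for every object $F\in\CP$.}
\end{equation}
This property is preserved by extensions, summands and $[1]$, so let $F=(\CU^*)^{\otimes i}\otimes\CQ^{\otimes j}$. Put $W=(V^*)^{\otimes i}\otimes V^{\otimes j}$, and let $K$ be the kernel of the natural surjection $W\otimes\CO\to F$. It is filtered by tensor products in which one factor is $\CQ^*$ or $\CU$, and each of the others is $\CU^*$, $\CQ$ or a trivial bundle. Since
\[
\CQ^*(1)=\Lambda^{N-k-1}\CQ,\qquad\CU(1)=\Lambda^{k-1}\CU^*,
\]
we get $K(1)\in\CP$. By lemma~\ref{vanishing}, $H^{>0}(X,K)=0$. Hence $F$ has no higher cohomology and $W\to H^0(X,F)$ is onto. It follows that $\LL_\CO F[-1]$ is the kernel of the surjection $H^0(X,F)\otimes\CO\to F$, which is a direct summand of $K$. This proves \eqref{stable}.

Now let $F\in\CP$ be a sheaf. Since $F(1)\in\CP$, lemma~\ref{vanishing} shows that $\LL_\CO F$ is the two-term complex $H^0(X,F)\otimes\CO\to F$ in degrees $-1$ and $0$. By \eqref{stable} it has no cohomology in degree $0$, and its cohomology $F_1$ in degree $-1$ satisfies $F_1(1)\in\CP$.
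\end{proof}

\begin{lemma}\label{positive}
For $(r,\lambda,\kappa)\in\Upsilon$ we have $\CG^\lambda\otimes\CT_r^\kappa(k)\in\CP$.
\end{lemma}
\begin{proof}
The partition $\lambda$ has at most $k-r$ rows. So by \eqref{filt} the bundle $\CG^\lambda(k-r)$ is filtered by summands of tensor products of $k-r$ bundles of the form $\Lambda^c\CQ^*(1)=\Lambda^{N-k-c}\CQ$. Hence $\CG^\lambda(k-r)\in\CP$.

It remains to see that $\CT_r^\kappa(r)\in\CP$. By \eqref{tres} this sheaf has a left resolution by sums of bundles $\CS^{\langle\tau\rangle}(r/2)$ with $\tau_1\le r/2$. Each of these is a summand of a tensor product of $r/2$ bundles $\CS^{\langle1^c\rangle}(1)$, $0\le c\le s$. If $r=0$ we are done. Otherwise $k\ge2$, and by lemma~\ref{fiber} the bundle $\CS^{\langle1^c\rangle}(1)=(\CS_2^{(1^c)})^*$ is a summand of a sum of copies of $\GG_\pi$, where $\pi$ is a symplectic form on $\kk^2$. Finally, $\GG_\pi$ is filtered by the bundles $\Lambda^i(\CQ\oplus\CQ)$, which lie in $\CP$.
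\end{proof}

\begin{proof}[Proof of theorem~\ref{odd}]
We start from the collection of proposition~\ref{sheaves} and disregard shifts of its members. Let $\mathbf B$ be its part with $r>0$. The remaining part consists of the $\CG^\lambda$ with $\lambda$ in the $k\times2s$ rectangle. By \eqref{res} it generates the same subcategory as the bundles $\Sigma^\lambda\CU^*$ with $\lambda$ in this rectangle.

Order the latter by increasing $\lambda_k$, and then by increasing $|\lambda|$. This order refines inclusion, so by lemma~\ref{dual}(1) we get a full exceptional collection
\[
\big(\mathbf B,\ \{\Sigma^\lambda\CU^*\}\big).
\]
The first bundle with $\lambda_k=c$ is $\CO(c)$. Go through the other bundles with $\lambda_k=c\ge s+1$ from left to right, and mutate each of them through $\CO(c),\CO(c-1),\dots,\CO(s+1)$. Since $\Sigma^\lambda\CU^*(-c)\in\CP$, lemma~\ref{syzygy} shows that every step replaces a vector bundle by the kernel of a surjection of vector bundles. The result is a full exceptional collection
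\[
\big(\mathbf B,\ \mathbf A,\ \CO(s+1),\dots,\CO(2s)\big),
\]
where $\mathbf A$ consists of vector bundles. Move the last $s$ objects to the front by tensoring them with $\omega_X=\CO(-k-2s)$:
\[
\big(\CO(-k-s+1),\dots,\CO(-k),\ \mathbf B,\ \mathbf A\big).
\]

Now mutate each sheaf $F$ of $\mathbf B$ to the left through these $s$ line bundles. By lemma~\ref{positive} we have $F(k)\in\CP$, so lemma~\ref{syzygy} applies $s$ times in succession. Hence $F$ is replaced by a sheaf $F_s$ that fits into an exact sequence
\[
0\to F_s\to\CO(-k-s+1)^{\oplus m_s}\to\dots\to\CO(-k)^{\oplus m_1}\to F\to0 .
\]
By proposition~\ref{sheaves}, the stalks of $F$ have projective dimension at most $s$. Therefore $F_s$ is locally free, and all members of the new collection are vector bundles.
\end{proof}

Theorems~\ref{nondeg} and~\ref{odd} together prove theorem~\ref{main}.

\begin{example}
For $X=\SGr(2,5)$ we have $s=1$. The part $\mathbf B$ is $(\mathcal I(-1),\CO(-1))$, where $\mathcal I$ is the ideal of the subvariety $\{U\ni v\}\cong\mathbb P^3$ of codimension two. One mutation through $\CO(-2)$ turns these sheaves into vector bundles of ranks $4$ and $8$.
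\end{example}

\section{Smooth Schubert varieties}\label{s_sch}

We use two results of Richmond and Slofstra \cite[\S3]{RS}. First, every smooth Schubert variety in $G/P$ is an iterated Zariski locally trivial fibration whose fibers are smooth Schubert varieties in Grassmannians of Levi subgroups of $G$. Second, they classify these fibers. In types $A$, $B$, $C$, $D$, each of them is isomorphic to an ordinary, symplectic, orthogonal or odd symplectic Grassmannian.

\begin{proof}[Proof of corollary~\ref{schubert}]
Each fiber has a full exceptional collection of vector bundles, by \cite{Ka1} for ordinary Grassmannians and by theorem~\ref{main} for the others. Apply lemma~\ref{fibration} at each stage of the fibration. Odd symplectic flag varieties are smooth Schubert varieties of symplectic groups \cite{Mi}, so they are included.
\end{proof}

\end{document}
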